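\documentclass[a4paper,reqno]{amsart}
\usepackage[totalwidth=14cm,totalheight=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf e}
\newcommand{\MA}{M\!A}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\I}{\mathrm I}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\step}[2]{\par\smallskip\noindent\emph{Step #1: #2}}

\begin{document}

\title[Complete surfaces of constant curvature]{Complete surfaces of constant curvature\\ in Minkowski 3-space}
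\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bonsante, Seppi and Smillie classified the entire surfaces of constant Gaussian curvature in Minkowski 3-space by lower semicontinuous functions on the circle. We sharpen this classification by proving that the surface is complete if and only if a series of Wiener type diverges at every point where the function is finite. This classifies the isometric immersions of the hyperbolic plane into Minkowski 3-space. We also extend their solution of the Minkowski problem to unbounded curvature functions, and we characterize the functions for which it is solvable in all regular domains other than wedges.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\R^{2,1}$ be $\R^3$ with the Lorentzian metric $dx_1^2+dx_2^2-dx_3^2$. By a \emph{convex entire surface} we mean the graph $\Sigma$ of a smooth function $f:\R^2\to\R$ with $|Df|<1$ and $D^2f>0$. Its \emph{Gaussian curvature} $\kappa>0$ is the determinant of the shape operator, and the induced Riemannian metric has curvature $-\kappa$. If $\kappa$ is a constant $K$, the surface is called CGC-$K$. Although $\Sigma$ is properly embedded, its metric need not be complete. The main purpose of this paper is to decide, from the asymptotic behavior of a CGC surface, whether it is complete.

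The asymptotic behavior is recorded by the \emph{null support function}
\[
\ph(\theta)=\sup_{p\in\Sigma}\langle p,\vec\theta\,\rangle\in\R\cup\{+\infty\}~,\qquad \vec\theta=(\cos\theta,\sin\theta,1)~.
\]
Call a function on the circle \emph{admissible} if it takes values in $\R\cup\{+\infty\}$, is lower semicontinuous, and is finite at three or more points. The sets $\mathcal D_\ph=\{p:\langle p,\vec\theta\,\rangle<\ph(\theta)\text{ for all }\theta\}$, with $\ph$ admissible, are the \emph{regular domains} which are not wedges. The main theorem of Bonsante, Seppi and Smillie \cite[Theorem A and Corollary C]{BSS1} says that, for each $K>0$, the map $\Sigma\mapsto\ph$ is a bijection from convex entire CGC-$K$ surfaces to admissible functions. We write $\Sigma_K(\ph)$ for the surface associated with $\ph$. Its domain of dependence is $\mathcal D_\ph$. In \cite[Section 8]{BSS1}, and again in \cite{BSS3}, the same authors ask which functions correspond to complete surfaces. The answer involves the following notion, named by analogy with Wiener's criterion in potential theory.

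\begin{defi*}
A point $\theta_0$ is \emph{$K$-thin} for $\ph$ if $\ph(\theta_0)<+\infty$ and
\[
\sum_{k\geq0}e^{-\sqrt K\,m_k}<+\infty~,\qquad\text{where}\qquad
m_k=\inf_{2^{-k-1}\leq|\theta-\theta_0|\leq2^{-k}}\frac{\ph(\theta)-\ph(\theta_0)}{|\theta-\theta_0|}
\]
and $e^{-\infty}=0$.
\end{defi*}

\begin{thmx}\label{thm main}
Let $K>0$ and let $\ph$ be admissible. The entire CGC-$K$ surface with domain of dependence $\mathcal D_\ph$ is complete if and only if $\ph$ has no $K$-thin point.
\end{thmx}

Up to time reversal, an isometric immersion of the hyperbolic plane $\Hyp^2$ into $\R^{2,1}$ is future-convex. So the next statement describes all of them.

\begin{corx}\label{cor immersions}
Smooth future-convex isometric immersions $\Hyp^2\to\R^{2,1}$, up to precomposition with isometries of $\Hyp^2$, are in bijection with the lower semicontinuous functions $\ph:\mathbb S^1\to\R\cup\{+\infty\}$, $\ph\not\equiv+\infty$, which have no $1$-thin point.
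\end{corx}

Thin points also describe how completeness fails. It is known \cite[Corollary E]{BSS2} that $\Sigma_K(\ph)$ is isometric to a convex domain, bounded by disjoint complete geodesics, in the plane of curvature $-K$.

\begin{thmx}\label{thm boundary}
The boundary geodesics of the metric completion of $\Sigma_K(\ph)$ are in natural bijection with the $K$-thin points of $\ph$.
\end{thmx}

The first isometric immersions of $\Hyp^2$ other than the hyperboloid are due to Hano and Nomizu \cite{HN}. Further complete examples were obtained by Li \cite{Li} for smooth $\ph$, by Barbot, B\'eguin and Zeghib \cite{BBZ} in the cocompact case, and by Bonsante and Seppi \cite{BS} for $\ph$ in the Zygmund class. The closest earlier work is \cite{BSS3}. To state its results, take $K=1$ and write $t=|\theta-\theta_0|$. Completeness is proved there if, at each $\theta_0$ where $\ph$ is finite, the difference $\ph(\theta)-\ph(\theta_0)$ is at most $Mt$ along a sequence, or at most $\frac14t\log\log(1/t)$ on one side. Incompleteness is proved if, at some $\theta_0$, this difference is at least $\eps t^\alpha$ with $\alpha<1$, or is infinite on one side and at least $\eps t\log(1/t)$ on the other. The intermediate range is left open, with $\ph(\theta)=|\theta\log|\theta||$ given as an undecided case. Theorem \ref{thm main} shows that this surface is incomplete. It also shows that completeness depends on $K$: for the profile $ct\log\log(1/t)$, it holds exactly when $c\sqrt K\leq1$ (Example \ref{ex loglog}).

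Each implication in Theorem \ref{thm main} requires only a one-sided bound on the curvature.

\begin{thmx}\label{thm variable}
Let $\Sigma$ be a convex entire surface with admissible null support function $\ph$.
\begin{enumerate}
\item If $\kappa\leq K$ and $\ph$ has no $K$-thin point, then $\Sigma$ is complete.
\item If $\kappa\geq K$ and $\ph$ has a $K$-thin point, then $\Sigma$ is incomplete.
\end{enumerate}
\end{thmx}

We next strengthen the existence and uniqueness statement itself. Identify $\Hyp^2$ with the Klein disk $\D$, so that the Gauss map $G$ of $\Sigma$ becomes $Df$. Let $\Omega_\ph\subset\D$ be the interior of the convex hull of $\{\ph<+\infty\}\subset\partial\D$. The \emph{Minkowski problem} in $\mathcal D_\ph$ asks for a convex entire surface with null support function $\ph$ and $\kappa=\psi\circ G$, for a given positive function $\psi$. After the partial results of \cite{Li,GJS,BS}, it was solved in \cite[Theorem F]{BSS1} for $\psi$ pinched between two positive constants. We replace the two bounds by conditions on the measure $\mu_\psi=\psi(z)^{-1}(1-|z|^2)^{-2}dz$:
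\begin{itemize}
\item[(M1)] some convex $v\in C^0(\overline\D)$ with $v|_{\partial\D}=0$ has Monge-Amp\`ere measure $\MA_v\geq\mu_\psi$;
\item[(M2)] $\mu_\psi(T)=+\infty$ for every \emph{sector} $T$, that is, every nondegenerate triangle with one vertex on $\partial\D$ and two vertices in $\D$.
\end{itemize}

\begin{thmx}\label{thm minkowski}
Let $\psi_-,\psi_+$ be positive continuous functions on $\D$ satisfying \emph{(M1)} and \emph{(M2)} respectively. Let $\ph$ be admissible and let $\psi\in C^\infty(\Omega_\ph)$ satisfy $\psi_-\leq\psi\leq\psi_+$. Then there is exactly one convex entire surface with null support function $\ph$, Gauss image contained in $\Omega_\ph$, and curvature $\psi\circ G$.
\end{thmx}

For instance one may take $ce^{-\alpha r}\leq\psi\leq C(1+r)$, where $r$ is the hyperbolic distance from the origin and $0\leq\alpha<2$. Neither condition can be weakened:

\begin{corx}\label{cor sharp}
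Let $\psi$ be smooth and positive on $\Hyp^2$. The Minkowski problem for $\psi$ is solvable in all regular domains other than wedges if and only if $\psi$ satisfies \emph{(M1)} and \emph{(M2)}, and then the solutions are unique. If $\psi=\psi(r)$, the two conditions read
\[
\int_0^\infty e^{-2r}\left(\int_0^r\frac{\sinh 2t}{\psi(t)}\,dt\right)^{1/2}dr<+\infty\qquad\text{and}\qquad\int_0^\infty\frac{dr}{\psi(r)}=+\infty~.
\]
\end{corx}

In a different direction, Nie and Seppi \cite{NS1,NS2} extended \cite{BSS1} to other convex cones and to particular right-hand sides arising in affine geometry. They already observed that entireness depends on the growth of the right-hand side at the vertex of an inscribed triangle, and that it fails when the growth is too slow. Condition (M2) is an exact form of that principle. See also \cite{Nie} on boundary slopes for Monge-Amp\`ere equations.

\subsection*{Strategy of the proofs}
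Fix $\theta_0$ and a second point where $\ph$ is finite. The corresponding null support planes meet in a spacelike line. We cut $\Sigma$ by the planes orthogonal to this line, and assemble the support functions of the resulting curves into a positive function $a(x,s)$ on $\R^2$. This is a version of the classical partial Legendre transform. It is also related to the timelike distance from a line, which is the main tool in the completeness results of \cite{BSS3}. The function $a$ solves
\[
a_{xx}=\kappa\,(1-a_x^2)^2(a-a_{ss})~,
\]
and incompleteness in the direction $\theta_0$ amounts to $\int_0^\infty a(0,s)\,ds<+\infty$.

The key point is to compare this equation with the linear equation $\Delta a=a$. If $\kappa\leq1$, then $a$ is a supersolution of the latter, and integrating against $e^{-|x|}$ bounds the series by the integral. If $\kappa\geq1$, we bound $a$ from above by $\delta\log(1+H)$, where $H$ is a sum of fundamental solutions with two poles for each term of the series.

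For Theorem \ref{thm minkowski} we keep the approximation scheme and the comparison principle of \cite{BSS1}, but no explicit CGC barrier is used. The boundary values are controlled by Aleksandrov's estimate, and entireness follows by measuring the gradient image of a sector.

\subsection*{Organization of the paper}
Section \ref{sec prelim} collects background material, and Section \ref{sec slices} introduces the function $a$. The two parts of Theorem \ref{thm variable} are established in Sections \ref{sec complete} and \ref{sec incomplete}. Section \ref{sec cgc} deduces the results on CGC surfaces. Section \ref{sec minkowski}, which relies only on Section \ref{sec prelim}, treats the Minkowski problem. Section \ref{sec open} lists some questions.

\section{Convex entire surfaces in Minkowski space}\label{sec prelim}

This section recalls the known results that we use. Statements from \cite{BSS1} are numbered as in its arXiv version.

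\subsection{Support functions}
We refer to \cite[Sections 1 and 2]{BSS1} for the following facts. Let $\Sigma$ be a convex entire surface, the graph of $f$. Distinct points of $\Sigma$ are spacelike separated, and $\Sigma$ projects homeomorphically onto every spacelike plane. The \emph{support function}
\[
u(z)=\sup_{p\in\Sigma}\langle p,(z,1)\rangle~,\qquad z\in\overline\D~,
\]
is the Legendre transform of $f$. It is convex and lower semicontinuous, and $u|_{\partial\D}=\ph$. The interior $\Omega_u$ of $\{u<+\infty\}$ is the Gauss image, $Du:\Omega_u\to\R^2$ is the inverse of $Df$, and
\begin{equation}\label{eq MA}
\det D^2u=\frac{1}{\kappa\circ G^{-1}}\,(1-|z|^2)^{-2}\qquad\text{on }\Omega_u~.
\end{equation}
Conversely, a lower semicontinuous convex function $u$ on $\overline\D$ is the support function of a convex entire surface if it is smooth on $\Omega_u$, with $D^2u>0$ and $Du(\Omega_u)=\R^2$.

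For admissible $\ph$, the convex envelope $h=\conv(\ph)$ is the supremum of the affine functions which are at most $\ph$ on $\partial\D$. It equals $\ph$ on $\partial\D$, and its supergraph is the convex hull of that of $\ph$ \cite[Proposition 2.7 and its proof]{BSS1}. In particular $u\leq h$. It also follows that, for an affine function $l\leq h$,
\begin{equation}\label{eq contact}
l(z)=h(z)\text{ for some }z\quad\Longrightarrow\quad l(\xi)=\ph(\xi)\text{ for some }\xi\in\partial\D~.
\end{equation}

\subsection{Tools from Monge-Amp\`ere equations}
For a convex function $u$, the measure $\MA_u(E)$ is the area of the image of $E$ under the subdifferential. It satisfies $\MA_{u+v}\geq\MA_u+\MA_v$ and is weakly continuous under locally uniform convergence. On a bounded convex domain $O\subset\R^2$ the following statements are classical \cite{Fig,TW}.
\begin{itemize}
\item \emph{Comparison.} If $u,v\in C^0(\overline O)$ are convex and $\MA_u\leq\MA_v$, then $u-v$ attains its minimum on $\partial O$.
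\item \emph{Existence.} Every finite Borel measure on $O$ equals $\MA_g$ for some convex $g\in C^0(\overline O)$ with $g|_{\partial O}=0$. If $O$ is strictly convex, any continuous boundary values can be prescribed.
\item \emph{Aleksandrov's estimate.} If $g\in C^0(\overline O)$ is convex and $g|_{\partial O}=0$, then $g(z)^2\leq C\,\mathrm{diam}(O)\,\dist(z,\partial O)\,\MA_g(O)$.
\item \emph{Regularity in dimension two.} If $\MA_u$ has a smooth positive density, then $u$ is smooth and $D^2u>0$.
\end{itemize}
We also need a comparison principle which allows infinite values.

\begin{prop}[{\cite[Proposition 3.12]{BSS1}}]\label{prop comparison}
Let $u$ be the support function of a convex entire surface, and let $O$ be a convex domain with $\Omega_u\subset O\subset\D$. If $v\in C^0(\overline O)$ is convex, $v\leq0$, and $\MA_v\geq\MA_u$ on $\Omega_u$, then $u\geq\conv(u|_{\partial O})+v$.
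\end{prop}

\begin{cor}\label{cor hyperboloid}
Suppose $\kappa\geq1$, and let $p\in\R^{2,1}$ satisfy $\langle p,\vec\theta\,\rangle\leq\ph(\theta)$ for all $\theta$. If $n$ is the future unit normal at a point $q\in\Sigma$, then $\langle q-p,n\rangle\geq-1$.
\end{cor}

\begin{proof}
Taking $O=\D$ and $v=-\sqrt{1-|z|^2}$ gives $u(z)\geq\langle p,(z,1)\rangle-\sqrt{1-|z|^2}$. At $z=G(q)$ we have $u(z)=\langle q,(z,1)\rangle$ and $n=(z,1)/\sqrt{1-|z|^2}$.
\end{proof}

\subsection{Geodesics of finite length}
A \emph{null frame at $\theta_0$} consists of future null vectors $\ell_0,\ell_1$, with $\ell_0$ parallel to $\vec\theta_0$ and $\langle\ell_0,\ell_1\rangle=-1/2$, and a unit vector $\ee$ orthogonal to both. It defines linear coordinates $(x,\tau,w)$ by $p=x\ee+2w\ell_0+2\tau\ell_1$. Thus
\[
\tau=-\langle p,\ell_0\rangle~,\qquad w=-\langle p,\ell_1\rangle~,\qquad\langle p,p\rangle=x^2-4\tau w~.
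\]
The fact that a geodesic of finite length singles out a null direction is due to \cite{BSS3}. We prove it in the form that we need.

\begin{lemma}\label{lem geodesic}
Let $\gamma:[0,t_*)\to\Sigma$, with $t_*<+\infty$, be a unit speed geodesic which does not extend to $t_*$. There is a unique $\theta_0$, called the \emph{direction} of $\gamma$, for which $\langle\gamma,\vec\theta_0\rangle$ is bounded. Moreover $\ph(\theta_0)<+\infty$, and in any null frame at $\theta_0$ the coordinates of $\gamma$ satisfy $\tau'<0$, $\tau''>0$ and $w''>0$. As $t\to t_*$, the coordinate $x$ converges, $\tau\to\inf_\Sigma\tau$ and $w'\to+\infty$.
\end{lemma}

\begin{proof}
The curve $\gamma$ leaves every compact set, so the Euclidean norm $|\gamma'|$ is unbounded. Choose $t_j\to t_*$ with $|\gamma'(t_j)|\to\infty$ and $\gamma'(t_j)/|\gamma'(t_j)|\to V$. Then $V$ is null. Since $\gamma''=\II(\gamma',\gamma')n$ is future timelike, so is $\gamma'(t_j)-\gamma'(t)$ for $t<t_j$. Hence $V$ is future-directed, and $\langle\gamma'(t),\gamma'(t_j)\rangle>1$, which gives $\langle\gamma'(t),V\rangle\geq0$.

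Let $\vec\theta_0$ be parallel to $V$, and take a null frame at $\theta_0$. We have $\tau'',w''>0$ and $\tau'\leq0$. So $\tau'<0$ and $\tau$ has a finite limit. Since $w(V)>0$, the increasing function $w'$ tends to $+\infty$. Eventually $x'^2=1+4\tau'w'\leq1$, so $x$ converges, and therefore $w\to+\infty$. It follows that $\langle\gamma,\vec\theta\,\rangle$ is bounded only for $\theta=\theta_0$. Finally, a point $q\in\Sigma$ with $\tau(q)<\lim\tau(\gamma(t))$ would be timelike separated from $\gamma(t)$ for $t$ near $t_*$. Thus $\lim\tau(\gamma(t))=\inf_\Sigma\tau$, and $\ph(\theta_0)$ is finite.
\end{proof}

\section{Analytical formulation}\label{sec slices}

In this section we encode the surface in a positive function on the plane, and express thinness in the same coordinates.

A translation of $\Sigma$ adds a smooth function to $\ph$. This changes the numbers $m_k$ by a bounded amount, so it preserves thinness. The homothety of ratio $\sqrt K$ replaces $(\kappa,\ph)$ by $(\kappa/K,\sqrt K\ph)$. We may therefore assume $K=1$, and we write \emph{thin} for $1$-thin.

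Until the end of Section \ref{sec incomplete}, $\Sigma$ is a convex entire surface with admissible $\ph$, and $\ph(\theta_0)<+\infty$. We pick $\theta_1\neq\theta_0$ with $\ph(\theta_1)<+\infty$, translate so that $\ph(\theta_0)=\ph(\theta_1)=0$, and take a null frame at $\theta_0$ with $\ell_1$ parallel to $\vec\theta_1$. Then $\inf_\Sigma\tau=\inf_\Sigma w=0$. Neither infimum is attained, because $\Sigma$ has no null tangent plane.

\subsection{Support functions of the slices}
Let $\Sigma_x$ be the slice of $\Sigma$ on which the first coordinate equals $x$. Let $N(s)=e^s\ell_0+e^{-s}\ell_1$, so that $(\ee,N',N)$ is an orthonormal frame with $N$ future timelike and $N''=N$. Define
\[
a(x,s)=\inf_{p\in\Sigma_x}\big(-\langle p,N(s)\rangle\big)=\inf_{\Sigma_x}\big(\tau e^s+we^{-s}\big)~.
\]

\begin{lemma}\label{lem graph}
The map $(x,\tau):\Sigma\to\R\times(0,\infty)$ is a diffeomorphism. The infimum defining $a(x,s)$ is attained at a unique point $P(x,s)$, and $P:\R^2\to\Sigma$ is a diffeomorphism. Along each slice $\tau_s<0$, and $\tau\to0$ as $s\to+\infty$.
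\end{lemma}

\begin{proof}
The projection onto the spacelike plane spanned by $\ee$ and $\ell_0-\ell_1$ is $(x,w-\tau)$. So $\Sigma_x$ is parametrized by $w-\tau\in\R$. As it is spacelike, $w$ increases and $\tau$ decreases along it. At one end $w\to+\infty$. There $\tau\to0$, for otherwise some points of $\Sigma_x$ would be timelike separated from a point of $\Sigma$ with smaller $\tau$. In the same way, at the other end $\tau\to+\infty$ and $w\to0$.

Since $\ell_0$ is transverse to $\Sigma$, the surface is thus a smooth graph $w=F(x,\tau)$ over $\R\times(0,\infty)$. Positivity of $\II$ gives $F_{\tau\tau}>0$. As $F(x,\cdot)$ decreases from $+\infty$ to $0$, the function $-F_\tau(x,\cdot)$ is a decreasing diffeomorphism of $(0,\infty)$. The infimum is attained exactly where $-F_\tau=e^{2s}$, and the remaining claims follow.
\end{proof}

\begin{prop}\label{prop equation}
The function $a$ is smooth and positive, with $|a_s|<a$, $|a_x|<1$, $a_{xx}>0$ and $\rho:=a-a_{ss}>0$. In the parametrization $P$,
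\begin{gather}
\I=(1-a_x^2)\,dx^2+(\rho\,ds-a_{xs}\,dx)^2~,\label{eq metric}\\
a_{xx}=\kappa\,(1-a_x^2)^2(a-a_{ss})~.\label{eq a}
\end{gather}
\end{prop}

\begin{proof}
At $P(x,s)$ we have $a=\tau e^s+we^{-s}$ and, by minimality, $a_s=\tau e^s-we^{-s}$. Hence $|a_s|<a$ and $P=x\ee+aN-a_sN'$. Differentiating $2\tau=e^{-s}(a+a_s)$ gives $2\tau_s=-e^{-s}\rho$, so $\rho>0$. Next,
\[
dP=(\ee+a_xN)\,dx+N'\,(\rho\,ds-a_{xs}\,dx)~.
\]
This proves \eqref{eq metric}, and $|a_x|<1$ because $\I$ is positive definite. The future unit normal is
\begin{equation}\label{eq normal}
n=\frac{N+a_x\ee}{\sqrt{1-a_x^2}}~,\qquad\text{so}\qquad \II=\langle dP,dn\rangle=\frac{a_{xx}\,dx^2+\rho\,ds^2}{\sqrt{1-a_x^2}}~.
\end{equation}
Since $\det\I=(1-a_x^2)\rho^2$, the identity $\kappa=\det\II/\det\I$ is \eqref{eq a}. It implies $a_{xx}>0$.
\end{proof}

We will often use the bound $|a_s|<a$ in its integrated form
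\begin{equation}\label{eq harnack s}
a(x,s')\leq e^{|s-s'|}a(x,s)~.
\end{equation}

\subsection{Thin points in a null frame}
Every future null vector is a positive multiple of $\ell_0$, of $\ell_1$, or of some $N(s)\pm\ee$. Set
\[
L_\pm(s)=\sup_{p\in\Sigma}\langle p,N(s)\pm\ee\rangle~,\qquad L_k=\inf_{k\leq s\leq k+1}\min\{L_+(s),L_-(s)\}~.
\]
Taking $p=P(x,s)$ gives
\begin{equation}\label{eq obstacle}
a(x,s)\geq\pm x-L_\pm(s)~.
\end{equation}
In particular $L_k>-\infty$.

\begin{lemma}\label{lem thin}
The point $\theta_0$ is thin if and only if $\sum_{k\geq0}e^{-L_k}<+\infty$.
\end{lemma}

\begin{proof}
Write $\ell_0+y\ee+y^2\ell_1=c(y)\,\vec\theta(y)$, with $c>0$ and $\theta(0)=\theta_0$. Differentiating at $y=0$ and taking Lorentzian norms gives $c(0)|\theta'(0)|=1$. For $y=\pm e^{-s}$ this vector is $|y|(N(s)\pm\ee)$. Therefore, as $y\to0$,
\[
\widetilde Q(y):=L_\pm(s)=\frac{c(y)\,\ph(\theta(y))}{|y|}=(1+O(|y|))\,Q(y)~,\qquad Q(y):=\frac{\ph(\theta(y))}{|\theta(y)-\theta_0|}~.
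\]
Both series have finite terms, so only their tails matter. These are $\sum_k\sup_{J_k}e^{-Q}$ and $\sum_k\sup_{\widetilde J_k}e^{-\widetilde Q}$, where $J_k=\{2^{-k-1}\leq|\theta(y)-\theta_0|\leq2^{-k}\}$ and $\widetilde J_k=\{e^{-k-1}\leq|y|\leq e^{-k}\}$.

Truncate the values of $Q$ and $\widetilde Q$ to the interval $[0,-\log|y|]$. This replaces the $k$-th term $t_k$ of either series by $\min\{1,\max\{t_k,\sup|y|\}\}$. Since $\sup|y|$ decays geometrically in $k$, convergence is unaffected. The two truncated functions differ by $O(|y\log|y||)$, which is bounded. Each set of one family meets a bounded number of sets of the other, so the two series converge together.
\end{proof}

\section{Completeness}\label{sec complete}

The goal of this section is the following proposition.

\begin{prop}\label{prop complete}
Suppose $\kappa\leq1$. If $\theta_0$ is the direction of an inextendable geodesic of finite length, then $\theta_0$ is thin.
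\end{prop}

By \eqref{eq a}, the hypothesis $\kappa\leq1$ gives $a_{xx}\leq a-a_{ss}$, that is,
\begin{equation}\label{eq super}
\Delta a\leq a\qquad\text{on }\R^2~.
\end{equation}

\subsection{A Harnack inequality}

\begin{lemma}\label{lem harnack}
If $\kappa\leq1$, there is a constant $C$ such that $a(0,s)\leq e^{2+C|x|}a(x,s)$ on $\R^2$.
\end{lemma}

\begin{proof}
Fix a smooth $\eta\geq0$ supported in $(-1,1)$, with integral $1$. Given $s$, let $A(x)=\int a(x,s+\sigma)\eta(\sigma)\,d\sigma$. By \eqref{eq harnack s}, $e^{-1}\leq A(x)/a(x,s)\leq e$. By \eqref{eq super} and \eqref{eq harnack s},
\[
A''(x)\leq\int a(x,s+\sigma)\big(\eta-\eta''\big)(\sigma)\,d\sigma\leq C^2A(x)~,
\]
where $C$ depends only on $\eta$. So $g=A'/A$ satisfies $g'\leq C^2-g^2$ on all of $\R$. If $g<-C$ at some point, then $g$ blows up in finite forward time. If $g>C$ at some point, it blows up in finite backward time. Hence $|g|\leq C$, and $A(0)\leq e^{C|x|}A(x)$.
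\end{proof}

\subsection{Proof of Proposition \ref{prop complete}}

\begin{proof}
Let $\gamma(t)=(x(t),\tau(t),w(t))$, $t\in[0,t_*)$, be the geodesic.

\step{1}{We show that $\int_0^\infty a(0,s)\,ds<+\infty$.}
By Lemma \ref{lem geodesic}, $x$ is bounded, $\tau\to0$, and $w'>0$ on some interval $[t_0,t_*)$. On this interval define $\lambda(t)>0$ and $s(t)$ by
\[
\tau'=-\lambda e^{-s}~,\qquad w'=\lambda e^{s}~.
\]
The unit speed condition reads $x'^2+4\lambda^2=1$, so $\lambda\leq1/2$. Since $e^{2s}=w'/|\tau'|$, Lemma \ref{lem geodesic} also gives $s'>0$ and $s\to+\infty$. Integrating $\tau'$ from $t$ to $t_*$, and $w'$ from $t_0$ to $t$, we obtain
\[
a(x(t),s(t))\leq\tau(t)e^{s(t)}+w(t)e^{-s(t)}=w(t_0)e^{-s(t)}+\int_{t_0}^{t_*}\lambda(r)e^{-|s(t)-s(r)|}\,dr~.
\]
By Lemma \ref{lem harnack}, there is therefore a constant $C$ such that, for all $\sigma\geq s(t_0)$,
\[
a(0,\sigma)\leq Ce^{-\sigma}+C\int_{t_0}^{t_*}e^{-|\sigma-s(r)|}\,dr~.
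\]
The right-hand side is integrable over $\sigma\geq s(t_0)$, because $t_*$ is finite.

\step{2}{We show that $b=a/(1+a)$ satisfies}
\begin{equation}\label{eq energy}
\int_1^\infty\!\!\int_\R e^{-|x|}\,b^2\,dx\,ds<+\infty~.
\end{equation}
By \eqref{eq super} and the concavity of $t\mapsto t/(1+t)$, we have $\Delta b\leq a/(1+a)^2=b-b^2$. Let $\chi_j:\R\to[0,1]$ be smooth, supported in $[0,j+1]$ and equal to $1$ on $[1,j]$, with $\int|\chi_j''|\leq C$ independently of $j$. Put $\beta(x)=\int b(x,s)\chi_j(s)\,ds$. As $0<b<1$,
\[
\beta-\beta''\geq\int(b^2+b_{ss})\chi_j\,ds\geq\int b^2\chi_j\,ds-C~.
\]
Both $\beta$ and $\beta'$ are bounded, since $|b_x|<1$. So integration by parts shows that $\int_{-R}^Re^{-|x|}(\beta-\beta'')\,dx\to2\beta(0)$ as $R\to\infty$. It follows that
\[
\int_1^j\!\!\int_\R e^{-|x|}b^2\,dx\,ds\leq2\beta(0)+2C\leq2\int_0^\infty a(0,s)\,ds+2C~.
\]
Letting $j\to\infty$ proves \eqref{eq energy}.

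\step{3}{We bound the series.}
Let $k\geq1$ with $L_k<+\infty$, and put $L_k^+=\max\{L_k,0\}$. Choose a sign and $s_k\in[k,k+1]$ with $L_\pm(s_k)\leq L_k+1$. If $\pm x\geq L_k^++4$, then $a(x,s_k)\geq3$ by \eqref{eq obstacle}. For such $x$ and all $s\in[k,k+1]$, \eqref{eq harnack s} gives $a(x,s)>1$, hence $b(x,s)>1/2$. So the strip $k\leq s\leq k+1$ contributes at least $\frac14e^{-L_k^+-4}$ to \eqref{eq energy}. Thus $\sum e^{-L_k^+}$ converges. This forces $L_k=L_k^+$ for large $k$, and $\theta_0$ is thin by Lemma \ref{lem thin}.
\end{proof}

\section{Incompleteness}\label{sec incomplete}

We now prove the converse, under the opposite bound on the curvature.

\begin{prop}\label{prop incomplete}
Suppose that $\kappa\geq1$ and that $\theta_0$ is thin. Then, for every $x\in\R$, the curve $s\mapsto P(x,s)$, $s\geq0$, has finite length, and $a(x,s)\to0$ as $s\to+\infty$.
\end{prop}

We keep these hypotheses throughout the section.

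\subsection{An a priori estimate}
Put $\widehat L_k=\min\{L_k,k\}$. By Lemma \ref{lem thin}, $\sum e^{-\widehat L_k}<+\infty$. For $s\geq0$ define
\[
\Lambda(s)=\inf_{k\geq0}\big(\widehat L_k+|s-k|\big)~.
\]
This function is finite and $1$-Lipschitz, and $\Lambda(s)\leq\widehat L_0+s\leq s$. Moreover
\begin{equation}\label{eq Lambda}
\sum_{j\geq0}e^{-\Lambda(j)}\leq\sum_{j,k\geq0}e^{-\widehat L_k-|j-k|}<+\infty~,
\end{equation}
so $\Lambda(s)\to+\infty$. We work in the open set
\[
U=\{(x,s):s>0,\ |x|<\Lambda(s)\}~.
\]
Since $\Lambda(0)\leq0$, every point of $\partial U$ satisfies $|x|=\Lambda(s)$.

\begin{lemma}\label{lem bounded}
The function $a$ is bounded on $\overline U$.
\end{lemma}

\begin{proof}
Let $M=2+2a(0,0)$. Given $(x,s)\in\overline U$, we check that $p=x\ee+MN(s)$ satisfies the hypothesis of Corollary \ref{cor hyperboloid}. Both $\langle p,\ell_0\rangle$ and $\langle p,\ell_1\rangle$ are negative. It remains to see that, for every $\sigma\in\R$,
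\[
\langle p,N(\sigma)\pm\ee\rangle=\pm x-M\cosh(s-\sigma)\leq L_\pm(\sigma)~.
\]
If $\sigma\in[k,k+1]$ with $k\geq0$, then
\[
L_\pm(\sigma)\geq\widehat L_k\geq\Lambda(s)-|s-\sigma|-1\geq|x|-2\cosh(s-\sigma)~.
\]
If $\sigma<0$, then \eqref{eq obstacle}, \eqref{eq harnack s} and $|x|\leq s\leq e^{s-\sigma}$ give
\[
L_\pm(\sigma)\geq-a(0,0)e^{-\sigma}\geq|x|-(1+a(0,0))e^{s-\sigma}\geq|x|-M\cosh(s-\sigma)~.
\]
Now apply the corollary at $q=P(x,s)$. By \eqref{eq normal} it yields $M-a\geq-\sqrt{1-a_x^2}$, so $a(x,s)\leq M+1$.
\end{proof}

\subsection{Construction of a barrier}
Let $\Gamma(x,s)=K_0(\sqrt{x^2+s^2})$, where $K_0$ is the modified Bessel function, so that $\Gamma/2\pi$ is the fundamental solution of $1-\Delta$. We use the following standard properties. Away from the origin, $\Gamma>0$ and $\Delta\Gamma=\Gamma$. Outside the unit disk, $\Gamma$ decays exponentially, and its first and second derivatives are bounded in absolute value by $C_0\Gamma$, for some $C_0\geq1$. Finally,
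\begin{equation}\label{eq bessel}
\int_\R\Gamma(x,s)\,ds=\pi e^{-|x|}~.
\end{equation}

Put $d_k=|\Lambda(k)|+2$ and
\[
H_0(x,s)=\sum_{k\geq0}\big(\Gamma(x-d_k,s-k)+\Gamma(x+d_k,s-k)\big)~.
\]
On $\overline U$ we have $|x|\leq|\Lambda(k)|+|s-k|$, so each pole $(\pm d_k,k)$ is at distance at least $\sqrt2$ from $\overline U$. Hence the series converges near $\overline U$, locally uniformly with two derivatives. On the other hand, a point $(x,s)\in\partial U$ is within distance $4$ of a pole with $k=\lfloor s\rfloor$. So $\inf_{\partial U}H_0>0$.

\begin{lemma}\label{lem barrier}
There is a constant $C$ such that $a\leq CH_0$ on $U$.
\end{lemma}

\begin{proof}
Let $\delta=(8C_0^3)^{-1/2}$. By Lemma \ref{lem bounded} we can choose $A>0$ with $a\leq\delta\log(1+AH_0)$ on $\partial U$. For $\eps>0$ set
\[
H=AH_0+\eps e^s~,\qquad B=\delta\log(1+H)~,\qquad q=\frac H{1+H}\in(0,1)~.
\]
On $U$ we have $\Delta H=H$ and $|H_x|,|H_{xx}|\leq C_0H$. Therefore $|B_x|\leq\delta C_0q\leq1/2$ and $B_{xx}\leq\delta C_0q$. Also $\Delta B\leq\delta q$, so that
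\begin{equation}\label{eq gain}
B-\Delta B\geq\delta\big(-\log(1-q)-q\big)\geq\tfrac12\delta q^2~.
\end{equation}

Suppose that $a>B$ somewhere in $U$. The sets $\overline U\cap\{s\leq S\}$ are compact, $a$ is bounded, $B\to+\infty$ uniformly as $s\to+\infty$, and $a\leq B$ on $\partial U$. So $a-B$ has a positive maximum at a point of $U$. At that point $a_x=B_x$, $0<a_{xx}\leq B_{xx}$ and $a_{ss}\leq B_{ss}$. Using \eqref{eq a} with $\kappa\geq1$, and the inequality $(1-t)^{-2}\leq1+4t$ for $0\leq t\leq1/4$, we find
\[
B-B_{ss}<a-a_{ss}\leq\frac{a_{xx}}{(1-a_x^2)^2}\leq(1+4B_x^2)B_{xx}~.
\]
Thus $B-\Delta B<4B_x^2B_{xx}\leq4\delta^3C_0^3q^3\leq\frac12\delta q^2$, contradicting \eqref{eq gain}.

Hence $a\leq B\leq\delta H$ on $U$. Letting $\eps\to0$ gives $a\leq\delta AH_0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop incomplete}}

\begin{proof}
Fix $x$. As $\Lambda\to+\infty$, there is $s_0$ such that $(x,s)\in U$ for $s\geq s_0$. By Lemma \ref{lem barrier}, \eqref{eq bessel} and \eqref{eq Lambda},
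\[
\int_{s_0}^\infty a(x,s)\,ds\leq2\pi Ce^{|x|}\sum_{k\geq0}e^{-d_k}<+\infty~.
\]
Together with \eqref{eq harnack s}, this gives $a(x,s)\to0$, and hence $a_s(x,s)\to0$. By \eqref{eq metric}, the length of the curve is
\[
\int_0^\infty(a-a_{ss})\,ds=a_s(x,0)+\int_0^\infty a(x,s)\,ds<+\infty~.\qedhere
\]
\end{proof}

\section{Classification of complete CGC surfaces}\label{sec cgc}

We now combine the two previous sections, and then give some examples.

\subsection{The completeness criterion}

\begin{proof}[Proof of Theorems \ref{thm variable} and \ref{thm main}]
Rescale so that $K=1$. If $\Sigma$ is incomplete, the Hopf-Rinow theorem provides an inextendable geodesic of finite length. When $\kappa\leq1$, its direction is thin by Proposition \ref{prop complete}. This proves (1). If $\kappa\geq1$ and there is a thin point, Proposition \ref{prop incomplete} provides a curve of finite length which leaves every compact set. This proves (2). Theorem \ref{thm main} is the case $\kappa\equiv K$.
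\end{proof}

\begin{proof}[Proof of Corollary \ref{cor immersions}]
The vertical projection of a spacelike surface does not decrease lengths. If the surface is complete, the projection is therefore a covering of $\R^2$, and hence a diffeomorphism. So the immersions in question, up to isometries of $\Hyp^2$, correspond to the complete convex entire CGC-$1$ surfaces. By \cite[Corollary C]{BSS1} and Theorem \ref{thm main}, these correspond to the admissible functions without thin points. An isolated point of $\{\ph<+\infty\}$ is thin, so a lower semicontinuous $\ph\not\equiv+\infty$ without thin points is automatically admissible.
\end{proof}

\subsection{The boundary of the metric completion}

\begin{proof}[Proof of Theorem \ref{thm boundary}]
Again let $K=1$. By \cite[Corollary E]{BSS2} (see also the introduction of \cite{BSS3}), $\Sigma$ is isometric to the interior $\mathcal C$ of the convex hull in $\Hyp^2$ of a subset of $\partial\Hyp^2$. We identify the two, and write $\partial\mathcal C$ for the boundary in $\Hyp^2$. Fix $o\in\mathcal C$. For $q\in\partial\mathcal C$, let $\Theta(q)$ be the direction of the geodesic $[o,q)$. It is thin by Proposition \ref{prop complete}. We show that, for each thin point $\theta_0$, the set $\Theta^{-1}(\theta_0)$ is exactly one boundary geodesic.

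Normalize as in Section \ref{sec slices}, and let $X(x,\tau)$ be the point of $\Sigma$ with coordinates $(x,\tau)$. By Proposition \ref{prop incomplete}, $X(x,\tau)$ converges to a point $E(x)\in\partial\mathcal C$ as $\tau\to0$.

\step{1}{The map $E:\R\to\partial\mathcal C$ preserves distances.}
On a level curve of $\tau$, the metric $dx^2-4\,d\tau\,dw$ reduces to $dx^2$. So for $x_0<x_1$,
\begin{equation}\label{eq level}
d\big(X(x_0,\eps),X(x_1,\eps)\big)\leq x_1-x_0~.
\end{equation}
Since $\tau$ is convex along geodesics, the segment between these two points lies in $\{\tau\leq\eps\}$. On the set $\{x_0\leq x\leq x_1,\ \tau\leq\eps\}$, the coordinate $s$ tends to $+\infty$ uniformly as $\eps\to0$, by Lemma \ref{lem graph}. The convex functions $a(\cdot,s)$ tend to $0$ pointwise as $s\to+\infty$, so $a_x\to0$ locally uniformly in $x$. By \eqref{eq metric}, the segment has length at least $(1-o(1))(x_1-x_0)$. Hence $d(E(x_0),E(x_1))=x_1-x_0$, and $E(\R)$ is a boundary geodesic.

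\step{2}{We have $E(\R)=\Theta^{-1}(\theta_0)$.}
For small $\eps$, convexity gives $\tau\leq\tau(o)$ on the segment from $o$ to $X(x,\eps)$. In the limit $0<\tau\leq\tau(o)$ on $[o,E(x))$, so $\Theta(E(x))=\theta_0$ by Lemma \ref{lem geodesic}. Conversely, let $\Theta(q)=\theta_0$. Along $[o,q)$ we have $\tau\to0$, and $x$ tends to a limit $x_\infty$. Then \eqref{eq level} shows that $q=E(x_\infty)$.
\end{proof}

\subsection{Examples}
The surfaces $\Sigma_K(\ph)$ foliate $\mathcal D_\ph$ \cite[Theorem D]{BSS1}. A $K$-thin point is $K'$-thin for every $K'>K$. So the values of $K$ for which the leaf is complete form an initial interval of $(0,\infty)$. Every type of initial interval occurs.

\begin{example}\label{ex loglog}
If $\ph$ is Lipschitz near $\theta_0$, then $m_k$ is bounded for large $k$, and $\theta_0$ is never $K$-thin. In particular all leaves are complete when $\ph$ is Lipschitz. Now let $\ph$ be locally Lipschitz away from $0$, with $\ph(0)=0$. Write $t=|\theta|$, let $c>0$, and suppose that $\ph$ has one of the following forms near $0$.
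\begin{itemize}
\item If $\ph=t\log(1/t)$, then $m_k=k\log2$ for large $k$, and no leaf is complete.
\item If $\ph=ct\log\log(1/t)$, the series behaves like $\sum k^{-c\sqrt K}$. The leaf is complete if and only if $K\leq c^{-2}$.
\item If $\ph=ct\big(\log\log(1/t)+2\log\log\log(1/t)\big)$, the series behaves like $\sum(k\log^2k)^{-c\sqrt K}$. The leaf is complete if and only if $K<c^{-2}$.
\end{itemize}
\end{example}

\begin{remark}
For smooth surfaces with $\kappa>0$, the four results of \cite{BSS3} quoted in the introduction follow from Theorem \ref{thm variable}. We quoted \cite[Theorem B]{BSS3} for the bound $\kappa\leq1$. In the arXiv version, the constant for $\kappa\leq\lambda^2$ is printed as $\lambda/4$, whereas rescaling the case $\lambda=1$ gives $1/(4\lambda)$. By Theorem \ref{thm variable} and Example \ref{ex loglog}, the optimal constant is $1/\lambda$.
\end{remark}

\section{The Minkowski problem with unbounded curvature}\label{sec minkowski}

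In this section we prove Theorem \ref{thm minkowski} and Corollary \ref{cor sharp}. Until Subsection \ref{subsec sharp} we assume the hypotheses of the theorem, and write $\Omega=\Omega_\ph$, $h=\conv(\ph)$ and $d(z)=\dist(z,\partial\Omega)$. By \eqref{eq MA}, the equation to be solved is $\MA_u=\mu_\psi$ on $\Omega$.

\subsection{Barriers at the boundary}
Let $\Omega^\delta$ be the open $\delta$-neighborhood of $\Omega$ in $\R^2$, and let $O_\delta=\Omega^\delta\cap\D$.

\begin{lemma}\label{lem boundary barrier}
For every $\eps>0$ there is a constant $C_\eps$ with the following property. For each $\delta\in(0,1)$ there is a convex function $v_{\eps,\delta}\in C^0(\overline{O_\delta})$, with $v_{\eps,\delta}\leq0$, such that
\[
\MA_{v_{\eps,\delta}}\geq\mu_\psi\qquad\text{and}\qquad v_{\eps,\delta}\geq-\eps-C_\eps\sqrt{d+\delta}\qquad\text{on }\Omega~.
\]
\end{lemma}

\begin{proof}
Let $v$ be given by (M1) for $\psi_-$, so that $\MA_v\geq\mu_\psi$ on $\Omega$. The set $\{v\leq-\eps\}$ is compact in $\D$. Hence the restriction $\nu$ of $\mu_\psi$ to $\Omega\cap\{v\leq-\eps\}$ is a finite measure. Solve $\MA_g=\nu$ on $\Omega^\delta$ with zero boundary values. On $\Omega$ we have $\dist(\cdot,\partial\Omega^\delta)\leq d+\delta$, so $g\geq-C_\eps\sqrt{d+\delta}$ by Aleksandrov's estimate. The function $\max\{v,-\eps\}$ has the same Monge-Amp\`ere measure as $v$ on the open set $\{v>-\eps\}$. So we can take $v_{\eps,\delta}=\max\{v,-\eps\}+g$.
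\end{proof}

Both existence and uniqueness will follow from the estimate
\begin{equation}\label{eq sandwich}
h-\eps-C_\eps\sqrt d\leq u\leq h\qquad\text{on }\Omega,\text{ for every }\eps>0~.
\end{equation}
Observe that it forces $u-h$ to tend to zero uniformly at $\partial\Omega$.

\subsection{Proof of existence and entireness}

\begin{proof}[Proof of the existence part of Theorem \ref{thm minkowski}]
We first solve the equation, and then show that the solution defines an entire surface.

\step{1}{We construct $u$.}
By \eqref{eq contact}, a subgradient of $h$ at a point of $\Omega$ is also a subgradient at a point of $\partial\D$. It is therefore a point where the Legendre transform of $h$ is not differentiable. Such points form a null set, so $\MA_h=0$ on $\Omega$.

Exhaust $\Omega$ by strictly convex domains $\Omega_j\Subset\Omega$, and solve $\MA_{u_j}=\mu_\psi$ on $\Omega_j$ with $u_j=h$ on $\partial\Omega_j$. By comparison, $h+v_{\eps,\delta}\leq u_j\leq h$. So a subsequence converges locally uniformly to a convex function $u$ with $\MA_u=\mu_\psi$. Letting $\delta\to0$, we see that $u$ satisfies \eqref{eq sandwich}. It is smooth, with $D^2u>0$.

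Extend $u$ by its lower limits on $\partial\Omega$ and by $+\infty$ outside $\overline\Omega$. The boundary values of a lower semicontinuous convex function are its limits along segments from the interior. So \eqref{eq sandwich} gives $u=h$ on $\overline\D\setminus\Omega$, and in particular $u|_{\partial\D}=\ph$.

\step{2}{We show that $Du(\Omega)=\R^2$.}
Given $p\in\R^2$, the function $u(z)-p\cdot z$ attains its minimum on $\overline\Omega$. It suffices to exclude that this happens on $\partial\Omega$. If it does, some affine function $l\leq u\leq h$ agrees with $h$ at a point. By \eqref{eq contact}, $l(\xi)=u(\xi)$ for some $\xi\in\partial\D$.

Let $\widehat T$ be a triangle whose vertices are $\xi$ and two other points where $\ph$ is finite. By convexity, $0\leq u-l\leq C|z-\xi|$ on $\widehat T$. Let $T$ be a sector with vertex $\xi$ whose other two vertices are interior to $\widehat T$. There is $c>0$ such that, for $z\in T\setminus\{\xi\}$, the disk of radius $c|z-\xi|$ about $z$ lies in $\widehat T$. Convexity on this disk gives $|D(u-l)(z)|\leq C(1+c)/c$. So $Du(T\setminus\{\xi\})$ is bounded. But its area is $\mu_\psi(T)\geq\mu_{\psi_+}(T)=+\infty$, a contradiction.

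Hence $u$ is the support function of a convex entire surface with null support function $\ph$ and Gauss image $\Omega$. By \eqref{eq MA}, its curvature is $\psi\circ G$.
\end{proof}

\subsection{Proof of uniqueness}

\begin{proof}[Proof of the uniqueness part of Theorem \ref{thm minkowski}]
Let $u$ be the support function of any solution. Since $u\leq h$ and $\Omega_u\subset\Omega$, we have $\Omega_u=\Omega$. The set $\partial O_\delta$ meets $\overline\Omega$ exactly in $\partial\D\cap\overline\Omega$, so $\conv(u|_{\partial O_\delta})=h$. Proposition \ref{prop comparison} gives $u\geq h+v_{\eps,\delta}$, and hence $u$ satisfies \eqref{eq sandwich}. The difference of two such functions therefore tends to zero uniformly at $\partial\Omega$. By comparison on the domains $\Omega_j$, it vanishes.
\end{proof}

\subsection{Sharpness of the hypotheses}\label{subsec sharp}

\begin{proof}[Proof of Corollary \ref{cor sharp}]
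If (M1) holds, Proposition \ref{prop comparison} gives $u\geq\conv(\ph)+v$ for the support function of any solution. So its Gauss image is $\Omega_\ph$. If (M2) holds too, existence and uniqueness follow from Theorem \ref{thm minkowski} with $\psi_\pm=\psi$.

Conversely, suppose that the problem is always solvable. For $\ph=0$, the support function is lower semicontinuous, nonpositive, and zero on $\partial\D$. It is thus continuous on $\overline\D$, which proves (M1).

Next let $T$ be a sector with vertex $\xi\in\partial\D$. Prolong its two sides through $\xi$ to obtain an inscribed triangle $\widehat T$. Let $\ph$ be zero at the vertices of $\widehat T$ and $+\infty$ elsewhere, and let $u$ be the support function of a solution. By the first paragraph, $\Omega_u$ is the interior of $\widehat T$. The set $\widehat T\setminus T$ is at positive distance from $\xi$. So there are $c>0$ and an open cone $V\subset\R^2$ containing $\xi$ such that $p\cdot(\xi-z)\geq c|p|$ for $p\in V$ and $z\in\widehat T\setminus T$. If $p=Du(z)$, then
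\[
p\cdot(\xi-z)\leq u(\xi)-u(z)\leq-\min u~.
\]
Since $Du$ is onto, every sufficiently large $p\in V$ must lie in $Du(T\cap\Omega_u)$. This set therefore has infinite area, which proves (M2).

Finally let $\psi=\psi(r)$, where $|z|=\tanh r$. The radial convex function $v_0$ with $v_0(0)=0$ and $\MA_{v_0}=\mu_\psi$ satisfies
\[
|Dv_0|^2=\frac1\pi\,\mu_\psi\big(\{|z|<\tanh r\}\big)=\int_0^r\frac{\sinh2t}{\psi(t)}\,dt~.
\]
Since $d|z|=dr/\cosh^2r$, it is bounded if and only if the first integral in the statement converges. If $v_0$ is bounded, then $v_0-\sup v_0$ satisfies (M1). If some $v$ satisfies (M1), comparison on concentric disks gives $v_0\leq-v(0)$.

As for (M2), a sector meets the circle of radius $\varrho$ in an arc of length comparable to $1-\varrho$, as $\varrho\to1$. Since $dr=d\varrho/(1-\varrho^2)$, it has infinite measure if and only if $\int_0^\infty dr/\psi=+\infty$.
\end{proof}

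\section{Open questions}\label{sec open}

Theorem \ref{thm boundary} lists the boundary geodesics of $\Sigma_K(\ph)$, but does not give their relative position in the hyperbolic plane. Can the distance between two of them be estimated in terms of $\ph$?

For the Minkowski problem, we have made (M1) explicit only for radial functions, and an equivalent integral condition for general $\psi$ would be desirable. Moreover, Corollary \ref{cor sharp} concerns all regular domains at once. We do not know a necessary and sufficient condition for solvability in a single given domain.

\end{document}
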